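\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\def\<{\langle}
\def\>{\rangle}
\def\Ee{\mathcal E}
\def\Fe{\mathcal F}
\def\Ge{\mathcal G}
\def\Tr{\operatorname{Tr}}
\def\Exp{\operatorname{Exp}}
\def\dist{\operatorname{dist}}
\def\eps{\varepsilon}

\begin{document}

\title[Local asymptotic normality and monotone metrics]
{Local asymptotic normality, monotone metrics and conversion of models
for a von Neumann algebra.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
{\small We prove Le Cam's theorem on local asymptotic normality for normal
states of an arbitrary von Neumann algebra. If a family of states is
differentiable in the $0$-embedding, then its localized tensor powers converge
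in the Le Cam distance to a quantum Gaussian shift. No condition on the
dimension, the support or the spectrum is needed. The same method shows that a
weakly convergent sequence of finite families of faithful density operators
converges strongly to its limit if and only if the minimal sufficient algebra
of the limit is injective. We then prove a converse to the monotonicity of
quantum Fisher information: $n$ copies of a compact regular model can be
converted with vanishing error into $rn$ copies of another model exactly when
the monotone metrics of the first dominate $r$ times those of the second on
the complexified tangent spaces.}

\section{Introduction}

In classical statistics, the role of the Fisher metric is explained by two
theorems. By Chentsov's theorem \cite{chentsov} it is, up to a factor, the only
Riemannian metric that decreases under Markov maps. By Le Cam's theorem
\cite{lecam} it is all that remains of a model in a large sample. More
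precisely, if $\theta\mapsto\sqrt{p_\theta}$ is differentiable in $L_2$, then
the family $p_{\theta+h/\sqrt n}^{\otimes n}$ and the Gaussian shift with the
same Fisher metric can be transformed into each other by Markov maps, with an
error that tends to zero uniformly for bounded $h$.

The quantum form of the first theorem is due to Petz \cite{petz96}. The
monotone metrics at a density matrix $\rho$ are the mixtures of the hermitian
forms
\begin{equation}\label{eq:petz}
g^\rho_s(X)=\Tr X^*\big((1-s)L_\rho+sR_\rho\big)^{-1}(X),\qquad 0\le s\le1,
\end{equation}
where $L_\rho$ and $R_\rho$ are the left and right multiplications. For a
general von Neumann algebra $M$, Jen\v cov\'a \cite{jencova} made the predual
into a manifold $\mathcal M_\alpha$ by means of the $\alpha$-embedding into a
non-commutative $L_p$-space, and constructed the dual connections and
divergences. The $0$-embedding sends a state $\varphi$ to $2\xi_\varphi$, where
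$\xi_\varphi\in L_2(M)$ is the square root of its density. Thus
differentiability in $\mathcal M_0$ is the exact counterpart of Le Cam's
hypothesis.

The second theorem is known in two forms. Strong local asymptotic normality
asserts the existence of channels in both directions. It was proved by
Gu\c t\u a and Kahn \cite{guka,kagu} for invertible density matrices with
distinct eigenvalues, using Schur--Weyl duality. It was extended to matrices of
lower rank in \cite{lanu}, and to pure states in infinite dimensions in
\cite{bgn}. The weak form, introduced by Gu\c t\u a and Jen\v cov\'a
\cite{guje}, asserts only the convergence of the moments of Connes cocycles.
Another weak form, which gives lower bounds for estimation, is developed in
\cite{fuya}. For classical experiments with finitely many parameter values,
weak and strong convergence coincide. In the quantum case they were compared in
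\cite{guje} under type I assumptions, and the general question was left open.

We show here that Le Cam's theorem holds in the strong form, under his own
hypothesis, for every von Neumann algebra (Theorem \ref{thm:lan}). The state
need not be faithful, and its modular operator may have any spectrum. The proof
uses no representation theory of the unitary groups. It rests on a criterion
for strong convergence in which one approximates both the limit algebra and its
commutant. The only other requirement is that the limit algebra be injective.

The same criterion answers the question of Gu\c t\u a and Jen\v cov\'a. Weak
convergence implies strong convergence if the minimal sufficient algebra of the
limit is injective. For sequences of experiments on injective algebras, this
condition is also necessary (Theorem \ref{thm:weak}). It can fail already for
pairs of density matrices. An analogous role of injectivity for the free
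Wasserstein distance was found in \cite{gjns}.

We then connect the two classical theorems. Let $\varphi_\theta$ and
$\psi_\theta$ be models with a compact parameter set, the first of them
regular. We determine the limit of the least error with which one channel turns
$\varphi_\theta^{\otimes n}$ into $\psi_\theta^{\otimes\lfloor rn\rfloor}$ for
all $\theta$ (Theorem \ref{thm:global}). This limit is zero if and only if
$$
r\,g_s^{\psi_\theta}(d\psi_\theta(c))\le
g_s^{\varphi_\theta}(d\varphi_\theta(c))
$$
for all $\theta$, all $s\in(0,1)$ and all complex tangent vectors $c$. So the
monotone metrics are the only obstructions to such a conversion. For orbits of
compact Lie groups in finite dimensions, the conversion rate of pure states was
found in \cite{ymst}. We understand that Yamaguchi and Tajima have announced
the mixed case for such orbits, with the same family of metrics and the
corresponding comparison of Gaussian shifts with finitely many modes. We claim
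no priority for those cases and do not use them.

Our results are qualitative. In contrast to \cite{kagu}, they give no bound on
the speed of convergence.

\section{Statistical experiments and injective algebras.}\label{sec:exp}

An experiment $\Ee=(M,\varphi_\theta:\theta\in\Theta)$ is a family of normal
states on a von Neumann algebra. We write u.c.p.\ for unital completely
positive, and call a normal u.c.p.\ map a channel. If
$\Fe=(N,\psi_\theta:\theta\in\Theta)$ is another experiment, the deficiency and
the Le Cam distance are
$$
\delta(\Ee,\Fe)=\inf_T\sup_\theta\|\varphi_\theta\circ T-\psi_\theta\|,\qquad
\bar\delta(\Ee,\Fe)=\max\{\delta(\Ee,\Fe),\delta(\Fe,\Ee)\},
$$
where $T$ runs over the channels $N\to M$. Both satisfy the triangle
inequality. We say that $\Ee_n$ converges strongly to $\Ee$ if
$\bar\delta(\Ee_n,\Ee)\to0$. The two lemmas of this section are standard in
substance, and we include proofs of the forms we need.

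\begin{lemma}\label{lemma:finite}
The infimum in $\delta(\Ee,\Fe)$ is attained. It equals the supremum of the
deficiencies of the restrictions to finite subsets of $\Theta$.
\end{lemma}

\begin{proof}
Let $\delta_0$ be this supremum. The u.c.p.\ maps $N\to M$ are compact in the
point-weak* topology, so one of them satisfies
$\|\varphi_\theta\circ T-\psi_\theta\|\le\delta_0$ for all $\theta$. Let
$\tilde T:N^{**}\to M$ be its normal extension. Let $z\in N^{**}$ be the
central projection with $N_*=zN^*$, and let $\sigma$ be a normal state of $N$.
Then $T'(b)=\tilde T(zb)+\sigma(b)\tilde T(1-z)$ is a channel, and
$$
\|\varphi_\theta\circ T'-\psi_\theta\|\le
\|\varphi_\theta\circ\tilde T(z\,\cdot)-\psi_\theta\|
+\varphi_\theta(\tilde T(1-z))=\|\varphi_\theta\circ T-\psi_\theta\|.
$$
\end{proof}

A von Neumann algebra $R\subset B(H)$ is injective if it is the range of a
u.c.p.\ projection on $B(H)$. Equivalently, every u.c.p.\ map from a unital
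C*-subalgebra of a C*-algebra into $R$ has a u.c.p.\ extension. Injective
algebras are semidiscrete, see \cite{connes} and \cite[Chapter 9]{broz}. This
means that the identity of $R$ is a point-weak* limit of maps
$\beta\circ\alpha$, where $\alpha:R\to M_k(\mathbb C)$ and
$\beta:M_k(\mathbb C)\to R$ are channels.

\begin{lemma}\label{lemma:semi}
Let $R\subset B(H)$ be injective, let $\varphi_\theta$ be finitely many normal
states of $R$ and let $\eps>0$. There are integers $k,l$, an isometry
$a:\mathbb C^k\to H\otimes\mathbb C^l$ and a channel
$\beta:M_k(\mathbb C)\to R$ such that, with $\alpha(x)=a^*(x\otimes1)a$,
$$
\|\varphi_\theta\circ\beta\circ\alpha-\varphi_\theta\|_{R_*}<\eps
\quad\mbox{for all }\theta.
$$
\end{lemma}

\begin{proof}
The maps $\beta\circ\alpha$ in the definition of semidiscreteness form a convex
set, as one sees by using block diagonal matrices. By the Hahn--Banach theorem,
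weak approximation of $(\varphi_\theta)$ in a finite power of $R_*$ can
therefore be replaced by norm approximation. Every channel
$R\to M_k(\mathbb C)$ has the form $a^*(x\otimes1)a$ with an isometry
$a:\mathbb C^k\to H\otimes\ell_2$. Such an isometry is a norm limit of
isometries into the spaces $H\otimes\mathbb C^l$.
\end{proof}

\section{Gaussian shifts.}\label{sec:gauss}

Inner products are linear in the second variable. Let $\Gamma(K)$ be the
symmetric Fock space over a Hilbert space $K$. The exponential vectors
$\Exp(v)$ span a dense subspace and satisfy
$\<\Exp(v),\Exp(w)\>=\exp\<v,w\>$. The vacuum is $\Omega=\Exp(0)$, and the Weyl
unitaries are given by
\begin{equation}\label{eq:weyl}
W(v)\Exp(w)=\exp\big(i\<v,w\>-\tfrac12\|v\|^2\big)\Exp(w+iv).
\end{equation}
They depend strongly continuously on $v$, and $W(v)W(w)$ is a scalar multiple
of $W(v+w)$. We will use Araki's duality theorem \cite{araki}.

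\begin{theorem}\label{thm:araki}
Let $L\subset K$ be a closed real subspace, and let
$L'=\{w\in K:\ \Im\<v,w\>=0\mbox{ for all }v\in L\}$. Then the commutant of
$\{W(v):v\in L\}$ is generated by $\{W(w):w\in L'\}$.
\end{theorem}

We realize the standard form of $M$ on the Haagerup space $L_2(M)$, see
\cite{terp}. The algebra acts by left multiplication and its commutant by right
multiplication. A normal state $\varphi$ is represented by a unique positive
unit vector $\xi=\xi_\varphi$. Let $e$ be the support of $\varphi$ and put
$$
K_\varphi=\{v\in L_2(M):\ \<\xi,v\>=0,\ (1-e)v(1-e)=0\}.
$$
A superscript $h$ will denote the self-adjoint part.

Let $\varphi_t$, $|t|<1$, be normal states with $\varphi_0=\varphi$, and
suppose that $\xi_{\varphi_t}$ has a derivative $\eta$ at $0$. Then
$\eta\in K_\varphi^h$. Indeed, $\<\xi,\eta\>=0$ by normalization, and
$(1-e)\eta(1-e)$ is both positive and negative, because $t$ takes both signs.
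The derivative of $\varphi_t$ itself is the functional
$$
X_\eta(a)=\Tr\,(\xi\eta+\eta\xi)a,\qquad a\in M.
$$

Call $a\in M$ centered if $\varphi(a)=0$. Let $\mathcal R_\varphi$ be the von
Neumann algebra on $\Gamma(K_\varphi)$ generated by $W(a\xi)$ for centered
$a\in M^h$. This is the algebra of fluctuations of the quantum central limit
theorem \cite{gvv}. For $\eta\in K^h_\varphi$, let $\gamma_\eta$ be the state
of $\mathcal R_\varphi$ given by the unit vector
$c_\eta=\exp(-\|\eta\|^2/2)\Exp(\eta)$. By (\ref{eq:weyl}),
\begin{equation}\label{eq:char}
\gamma_\eta(W(a\xi))=\exp\big(iX_\eta(a)-\tfrac12\varphi(a^2)\big).
\end{equation}
A family of such states is called a Gaussian shift.

The inner products
$\<c_\eta,c_{\eta'}\>=\exp(-\|\eta-\eta'\|^2/2)$ and
$\<\xi_\varphi,\xi_\psi\>$ lie in $[0,1]$. From $1-\exp(-t)\le t$ and
$1-t^m\le m(1-t)$ we get
\begin{equation}\label{eq:lip}
\|\gamma_\eta-\gamma_{\eta'}\|\le2\|\eta-\eta'\|,\qquad
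\|\varphi^{\otimes m}-\psi^{\otimes m}\|\le2\sqrt m\,\|\xi_\varphi-\xi_\psi\|.
\end{equation}

\begin{lemma}\label{lemma:commutant}
The commutant of $\mathcal R_\varphi$ is generated by the operators $W(\xi a)$
for centered $a\in M^h$. The algebra $\mathcal R_\varphi$ is injective.
\end{lemma}

\begin{proof}
Write $H=L_2(M)$. Let $L_l$ and $L_r$ be the closures of the sets of vectors
$a\xi$ and $\xi a$ with centered $a\in M^h$. Let $L_l^e$ and $L_r^e$ be the
same spaces for the algebra $eMe$. With respect to the decomposition
$$
K_\varphi=(eHe\ominus\mathbb C\xi)\oplus(1-e)He\oplus eH(1-e)
$$
we have $L_l=L^e_l\oplus(1-e)He\oplus0$ and $L_r=L^e_r\oplus0\oplus eH(1-e)$.

The vector $\xi$ is cyclic and separating for $eMe$ on $eHe$. By the
Tomita--Takesaki theorem, the symplectic complement of $(eMe)^h\xi$ in $eHe$ is
the closure of $\xi(eMe)^h$. After removing the summand $\mathbb C\xi$, the
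complement of $L_l^e$ is $L_r^e$. Hence $L_l'=L_r$, and Theorem \ref{thm:araki}
gives the first statement.

The unitaries $W(\xi a)$ generate a nilpotent group whose commutant is
$\mathcal R_\varphi$. Averaging the conjugations by this group with an
invariant mean gives a u.c.p.\ projection onto $\mathcal R_\varphi$.
\end{proof}

\section{A criterion for strong convergence.}

Let $\omega$ be a free ultrafilter on $\mathbb N$, and let $H_\omega$ be the
ultraproduct of Hilbert spaces $H_n$. A bounded sequence of vectors or
operators defines a vector $(\xi_n)_\omega\in H_\omega$ or an operator
$(x_n)_\omega$ on $H_\omega$.

Let $V:H\to H_\omega$ be an isometry and let $M_n\subset B(H_n)$ be von Neumann
algebras. We say that a unitary $u\in B(H)$ lifts to $(M_n)$ if there are
unitaries $u_n\in M_n$ with $(u_n)_\omega V=Vu$. In this case also
$(u_n^*)_\omega V=Vu^*$.

\begin{prop}\label{prop:criterion}
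Let $\Theta$ be finite. Let $\Ee_n=(M_n,\varphi_{n,\theta})$ and
$\Ee=(R,\varphi_\theta)$ be experiments given by unit vectors
$\xi_{n,\theta}\in H_n$ and $\xi_\theta\in H$, where $R\subset B(H)$ is
injective. Suppose that there is an isometry $V:H\to H_\omega$ such that
\begin{enumerate}
\item[(i)] $V\xi_\theta=(\xi_{n,\theta})_\omega$ for all $\theta$,
\item[(ii)] $R$ is generated by unitaries that lift to $(M_n)$,
\item[(iii)] $R'$ is generated by unitaries that lift to $(M_n')$.
\end{enumerate}
Then $\lim_\omega\bar\delta(\Ee_n,\Ee)=0$.
\end{prop}

\begin{proof}
Fix $\eps>0$ and take $a,\alpha,\beta$ from Lemma \ref{lemma:semi}.

We first produce $\Ee_n$ from $\Ee$. Choose representatives of the $k$ columns
of $(V\otimes1)a$ and orthonormalize them. For $\omega$-almost all $n$ this
gives isometries $a_n:\mathbb C^k\to H_n\otimes\mathbb C^l$ with
$(a_n)_\omega=(V\otimes1)a$. Define channels
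$$
T_n:M_n\to R,\qquad T_n(x)=\beta\big(a_n^*(x\otimes1)a_n\big).
$$
Let $x_n\in M_n$ be arbitrary contractions and put $x=V^*(x_n)_\omega V$. This
operator commutes with every unitary that lifts to $(M_n')$. By (iii), $x$ lies
in the unit ball of $R$. Moreover,
$$
\lim_\omega a_n^*(x_n\otimes1)a_n=\alpha(x),\qquad
\lim_\omega\varphi_{n,\theta}(x_n)=\varphi_\theta(x),
$$
where the second equality follows from (i). Hence
$$
\lim_\omega|\varphi_\theta(T_n(x_n))-\varphi_{n,\theta}(x_n)|
=|\varphi_\theta(\beta\alpha(x))-\varphi_\theta(x)|\le\eps.
$$
As the $x_n$ were arbitrary,
$\lim_\omega\|\varphi_\theta\circ T_n-\varphi_{n,\theta}\|\le\eps$ for each
$\theta$.

Next we produce $\Ee$ from $\Ee_n$. Factoring the Choi matrix of $\beta$, we
can write $\beta(y)=w^*(y\otimes1)w$, where $w$ is a column of $k^2$ elements
of $R$ and $w^*w=1$. Let $A$ be the $*$-algebra generated by the unitaries in
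(ii). By the Kaplansky density theorem, there is a column $v$ over $A$ with
$\|v\|\le1$ and $\|(v-w)\xi_\theta\|<\eps$ for all $\theta$.

There is a bounded sequence of columns $v_n$ over $M_n$ such that, entry by
entry, $(v_n)_\omega V=Vv$ and $(v_n^*)_\omega V=Vv^*$. Let
$f(t)=\min\{1,t^{-1/2}\}$. Then $(f(v_n^*v_n))_\omega V=Vf(v^*v)=V$, so the
contractions $w_n=v_nf(v_n^*v_n)$ also satisfy $(w_n)_\omega V=Vv$. With $\tau$
the normalized trace, define channels
$$
\beta_n:M_k(\mathbb C)\to M_n,\qquad
\beta_n(y)=w_n^*(y\otimes1)w_n+\tau(y)(1-w_n^*w_n).
$$
By (i),
$$
\lim_\omega\varphi_{n,\theta}(\beta_n(y))
=\<v\xi_\theta,(y\otimes1)v\xi_\theta\>+\tau(y)(1-\|v\xi_\theta\|^2),
$$
which differs from $\varphi_\theta(\beta(y))$ by at most $4\eps\|y\|$. The
limit is uniform for $\|y\|\le1$, since $M_k(\mathbb C)$ is finite dimensional.
Therefore
$\lim_\omega\|\varphi_{n,\theta}\circ\beta_n\circ\alpha-\varphi_\theta\|
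\le5\eps$. Since $\Theta$ is finite and $\eps$ is arbitrary, the proof is
complete.
\end{proof}

If the hypotheses hold for every free ultrafilter, then $\Ee_n$ converges
strongly to $\Ee$. Note that the algebras $M_n$ need not be injective.

\section{Local asymptotic normality.}

We state the theorem with a moving base point, which will be needed in Section
\ref{sec:global}.

\begin{theorem}\label{thm:lan}
Let $M$ be a von Neumann algebra and $I$ a set. Let $\varphi$, $\varphi_n$ and
$\varphi_{n,h}$, $h\in I$, be normal states with vectors $\xi$, $\xi_n$ and
$\xi_{n,h}$ in $L_2(M)^+$. Let $m_n\to\infty$ be integers. Suppose that
$\xi_n\to\xi$ and that
$$
\sqrt{m_n}\,(\xi_{n,h}-\xi_n)\to\eta_h\quad\mbox{uniformly in }h,
$$
where $\{\eta_h\}$ is a relatively compact subset of $K^h_\varphi$. Then
$(M^{\otimes m_n},\varphi_{n,h}^{\otimes m_n}:h\in I)$ converges strongly to
the Gaussian shift $(\mathcal R_\varphi,\gamma_{\eta_h}:h\in I)$.
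\end{theorem}

\begin{proof}
Assume first that $I$ is finite. We write $m=m_n$, put
$H_n=L_2(M)^{\otimes m}$, fix a free ultrafilter $\omega$ and verify the
hypotheses of Proposition \ref{prop:criterion}.

Say that a sequence $\zeta_n\in L_2(M)$ has type
$(\lambda,v)\in\mathbb C\times K_\varphi$ if
$$
m(\<\xi_n,\zeta_n\>-1)\to\lambda,\qquad\sqrt m\,(\zeta_n-\xi_n)\to v.
$$
For every $v\in K_\varphi$, the sequence $\xi_n+(v-\<\xi_n,v\>\xi_n)/\sqrt m$
has type $(0,v)$. If $\zeta_n$ and $\zeta'_n$ have types $(\lambda,v)$ and
$(\lambda',v')$, then the identity
$$
\<\zeta_n,\zeta_n'\>=1+(\<\zeta_n,\xi_n\>-1)+(\<\xi_n,\zeta'_n\>-1)
+\<\zeta_n-\xi_n,\zeta'_n-\xi_n\>
$$
shows that $\<\zeta_n,\zeta_n'\>^m\to\exp(\bar\lambda+\lambda'+\<v,v'\>)$.
Hence there is an isometry $V:\Gamma(K_\varphi)\to H_\omega$ such that
\begin{equation}\label{eq:V}
V\big(\exp(\lambda)\Exp(v)\big)=(\zeta_n^{\otimes m})_\omega
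\end{equation}
for every sequence of type $(\lambda,v)$.

We have $\<\xi_n,\xi_{n,h}\>=1-\|\xi_{n,h}-\xi_n\|^2/2$, so $\xi_{n,h}$ has
type $(-\|\eta_h\|^2/2,\eta_h)$. Thus
$Vc_{\eta_h}=(\xi_{n,h}^{\otimes m})_\omega$, which is condition (i).

Let $a\in M^h$ with $\varphi(a)=0$. Put $a_n=a-\varphi_n(a)$ and
$u_n=\exp(ia_n/\sqrt m)$. Then $a_n\to a$ in norm and $\<a_n\xi_n,\xi_n\>=0$.
For a sequence $\zeta_n$ of type $(\lambda,v)$,
$$
\<\xi_n,u_n\zeta_n\>=\<\xi_n,\zeta_n\>
+\frac i{\sqrt m}\<a_n\xi_n,\zeta_n-\xi_n\>
-\frac1{2m}\<\xi_n,a_n^2\zeta_n\>+O(m^{-3/2}).
$$
It follows that $u_n\zeta_n$ has type
$$
\big(\lambda+i\<a\xi,v\>-\tfrac12\|a\xi\|^2,\ v+ia\xi\big).
$$
By (\ref{eq:weyl}) and (\ref{eq:V}), $(u_n^{\otimes m})_\omega V=VW(a\xi)$.
This is condition (ii).

The same computation for $\zeta_nu_n$, with $\xi a$ in place of $a\xi$, shows
that $W(\xi a)$ lifts to the right multiplications by $u_n^{\otimes m}$. These
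commute with $M^{\otimes m}$. By Lemma \ref{lemma:commutant}, condition (iii)
holds and $\mathcal R_\varphi$ is injective. This proves the theorem for finite
$I$.

For general $I$, choose a finite set $I_0\subset I$ such that
$\{\eta_h:h\in I_0\}$ is an $\eps$-net in $\{\eta_h\}$, and use the channels
obtained for $I_0$. By (\ref{eq:lip}) and the uniform convergence, the upper
limit of their errors on $I$ is at most $4\eps$.
\end{proof}

\begin{coro}\label{coro:lan}
Let $\varphi_\theta$ be normal states of a von Neumann algebra, parametrized by
an open subset of a real Banach space $B$. Suppose that
$\theta\mapsto\xi_{\varphi_\theta}$ has a Fr\'echet derivative $D$ at
$\theta_0$. Then for every compact set $I\subset B$, the experiments
$(\varphi_{\theta_0+h/\sqrt n}^{\otimes n}:h\in I)$ converge strongly to
$(\gamma_{Dh}:h\in I)$.
\end{coro}

\begin{proof}
Put $\varphi_n=\varphi=\varphi_{\theta_0}$. By Section \ref{sec:gauss}, the
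range of $D$ lies in $K^h_\varphi$, so Theorem \ref{thm:lan} applies.
\end{proof}

A measurement composed with a channel is again a measurement. Hence, for every
bounded loss function, the Bayes and minimax risks of these local experiments
converge to those of the Gaussian shift.

\section{Weak and strong convergence.}

In this section $\Theta$ is finite, $0\in\Theta$ is a fixed element and all
states are faithful. For $\Ee=(M,\varphi_\theta)$, let
$u_\theta(t)=[D\varphi_\theta:D\varphi_0]_t$ be the Connes cocycles. By a word
we mean a formal product of symbols $u_\theta(t)$ and $u_\theta(t)^*$. A word
$w$ can be evaluated in any experiment, and we write $w_n$ for its value in
$\Ee_n$. Following \cite{guje}, $\Ee_n$ converges weakly to $\Ee$ if
$\varphi_{n,0}(w_n)\to\varphi_0(w)$ for every word.

The cocycles generate the minimal sufficient subalgebra $R\subset M$. We use
two consequences of Petz's theory of sufficiency \cite{petz88,jepe}. First,
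there is a normal conditional expectation onto $R$ that preserves every
$\varphi_\theta$. So the restriction of $\Ee$ to $R$ has the same cocycles and
is at Le Cam distance zero from $\Ee$. Second, a channel $R\to R$ that
preserves every $\varphi_\theta$ fixes the cocycles, and hence is the identity.

\begin{theorem}\label{thm:weak}
Let $\Ee_n=(M_n,\varphi_{n,\theta})$ converge weakly to $\Ee$, and let $R$ be
the minimal sufficient subalgebra of $\Ee$.
\begin{enumerate}
\item[(a)] If $R$ is injective, then $\Ee_n$ converges strongly to $\Ee$.
\item[(b)] If the $M_n$ are injective and $\Ee_n$ converges strongly to $\Ee$,
then $R$ is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $M=R$, and that all algebras act in standard form. Let
$\xi_\theta$ be the positive vector of $\varphi_\theta$, let $J$ be the modular
conjugation and let $\Delta_\theta=\Delta_{\varphi_\theta,\varphi_0}$ be the
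relative modular operator. Then $\Delta_\theta^{it}=u_\theta(t)\Delta_0^{it}$
and $\Delta_\theta^{1/2}\xi_0=\xi_\theta$. The same objects for $\Ee_n$ carry
an index $n$.

(a) Fix a free ultrafilter $\omega$. By weak convergence,
$Vw\xi_0=(w_n\xi_{n,0})_\omega$ defines an isometry on $H=L_2(R)$. Every word
lifts to $(M_n)$, so condition (ii) of Proposition \ref{prop:criterion} holds.

Since $\sigma^{\varphi_0}_t(u_\theta(s))=u_\theta(t)^*u_\theta(t+s)$, we have
$\Delta_\theta^{it}w\xi_0=w'\xi_0$, where the word $w'$ depends only on $w$,
$\theta$ and $t$. Let $x$ be a linear combination of words. By L\'evy's
continuity theorem, the spectral measure of $\log\Delta_{n,\theta}$ at
$x_n\xi_{n,0}$ converges weakly to that of $\log\Delta_\theta$ at $x\xi_0$.
Hence $V^*(f(\Delta_{n,\theta}))_\omega V=f(\Delta_\theta)$ for every bounded
continuous function $f$ on $(0,\infty)$. Applying this to $f$ and to $|f|^2$,
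we obtain
\begin{equation}\label{eq:modular}
(f(\Delta_{n,\theta}))_\omega V=Vf(\Delta_\theta).
\end{equation}

Take $f(t)=\sqrt t/(1+\sqrt t)$. Then
$Jf(\Delta_0)x\xi_0=f(\Delta_0)x^*\xi_0$, and the same identity holds in each
$\Ee_n$. The vectors $f(\Delta_0)x\xi_0$ are dense, so (\ref{eq:modular}) gives
$(J_n)_\omega V=VJ$. Consequently $JwJ$ lifts to $(M_n')$ for every word $w$.
This is condition (iii).

Now take $f_L(t)=\min\{\sqrt t,L\}$. Since $(\sqrt t-f_L(t))^2\le t-f_L(t)^2$,
$$
\|\xi_{n,\theta}-f_L(\Delta_{n,\theta})\xi_{n,0}\|^2
\le1-\|f_L(\Delta_{n,\theta})\xi_{n,0}\|^2 .
$$
By (\ref{eq:modular}),
$\|(\xi_{n,\theta})_\omega-Vf_L(\Delta_\theta)\xi_0\|^2
\le1-\|f_L(\Delta_\theta)\xi_0\|^2$. Letting $L\to\infty$ gives condition (i),
and (a) follows.

(b) Let $T_n:M_n\to R$ and $S_n:R\to M_n$ be channels realizing the strong
convergence. Then $\varphi_\theta\circ T_n\circ S_n\to\varphi_\theta$. Extend
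$S_n$ to a u.c.p.\ map $\tilde S_n:B(H)\to M_n$, and let $P:B(H)\to R$ be a
point-weak* cluster point of $T_n\circ\tilde S_n$. The restriction of $P$ to
$R$ preserves every $\varphi_\theta$. It is normal, because $\varphi_0$ is
faithful and normal. Therefore it is the identity, and $P$ is a u.c.p.\
projection onto $R$.
\end{proof}

\begin{example}
Let $a,b$ be the generators of the free group $\mathbb F_2$, viewed as
unitaries in its group von Neumann algebra with trace $\tau$. Choose a
decreasing sequence of normal subgroups of finite index with trivial
intersection. Let $a_n,b_n$ be the matrices of $a,b$ in the regular
representations of the quotients. Put $A=\arg a$ and $B=\arg b$, with values in
$(-\pi,\pi]$, and define $A_n,B_n$ in the same way.

The $*$-moments of $(a_n,b_n)$ in the normalized trace converge to those of
$(a,b)$. The function $\arg$ is bounded and continuous outside one point, and
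the distributions of $a$ and $b$ have no atoms. Hence the moments of
$(A_n,B_n)$ converge to those of $(A,B)$.

Let $\Ee_n$ be the pair of density matrices proportional to $\exp A_n$ and
$\exp(A_n+B_n)$. Let $\Ee$ be the corresponding pair of densities with respect
to $\tau$. Up to a scalar factor, the cocycle is $\exp(it(A+B))\exp(-itA)$, so
$\Ee_n$ converges weakly to $\Ee$. Differentiating at $t=0$, we see that $R$
contains $B$. It therefore contains $b$ and
$\sigma_1^{\varphi_0}(b)=aba^{-1}$. These generate a free group factor, so the
finite algebra $R$ is not injective. By Theorem \ref{thm:weak} (b), $\Ee_n$
does not converge strongly to $\Ee$.
\end{example}

\section{Comparison of Gaussian shifts.}

For a normal state $\varphi$ and $a\in M$, put
$$
q_s(a)=(1-s)\varphi(a^*a)+s\varphi(aa^*),\qquad0\le s\le1.
$$
For $X\in M_*$ and $0<s<1$, define
$$
g_s^\varphi(X)=\sup\{|X(a)|^2:\ a\in M,\ q_s(a)\le1\}.
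$$
For invertible density matrices this is (\ref{eq:petz}). By the Schwarz
inequality, every channel $T$ satisfies
\begin{equation}\label{eq:monotone}
g_s^{\varphi\circ T}(X\circ T)\le g_s^\varphi(X).
\end{equation}
If $X(1)=0$, the supremum may be restricted to centered $a$.

Let $A_\varphi$ be the Hilbert space obtained from the centered elements of $M$
by separation and completion in the norm $\|a\|_\varphi^2=q_0(a)+q_1(a)$. The
involution, the forms $q_s$ and the map $a\mapsto a\xi\in K_\varphi$ extend
continuously to $A_\varphi$. So do the functionals $X_\eta$, since
$|X_\eta(a)|\le\|\eta\|(\|a\xi\|+\|a^*\xi\|)$. Formula (\ref{eq:char}) remains
true for $a\in A_\varphi^h$, with $q_0(a)$ in place of $\varphi(a^2)$.

We will need the following result of Li and Sze \cite{lisze} on higher rank
numerical ranges.

\begin{theorem}\label{thm:lisze}
Two hermitian forms on a finite dimensional complex space vanish on a common
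subspace of dimension $m$ if and only if each of their real linear combinations
is nonnegative on some subspace of dimension $m$.
\end{theorem}

\begin{lemma}\label{lemma:forms}
Let $Q_0,Q_1$ be hermitian forms on a complex vector space $L$. Suppose that
for each $s\in[0,1]$ the form $Q_s=(1-s)Q_0+sQ_1$ is positive definite on some
subspace of dimension $m$. Then there is a subspace of dimension $m$ on which
both $Q_0$ and $Q_1$ are nonnegative.
\end{lemma}

\begin{proof}
Positive definiteness on a given subspace of dimension $m$ is an open condition
in $s$. So finitely many subspaces suffice, and we may assume that $L$ is
finite dimensional. On $L\oplus\mathbb C^m\oplus\mathbb C^m$ consider
$$
\tilde Q_0(x,y,z)=Q_0(x)-|y|^2,\qquad\tilde Q_1(x,y,z)=Q_1(x)-|z|^2.
$$
The form $c_0\tilde Q_0+c_1\tilde Q_1$ is nonnegative on the second summand if
$c_0\le0$, and on the third if $c_1\le0$. If $c_0,c_1>0$, it is nonnegative on
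an $m$-dimensional subspace of $L$. By Theorem \ref{thm:lisze}, both forms
vanish on some subspace of dimension $m$. The projection to $L$ is injective on
this subspace, and its image has the required property.
\end{proof}

Let $\varphi$ and $\psi$ be normal states of $M$ and $N$. Let
$D:\mathbb R^d\to K_\varphi^h$ and $D':\mathbb R^d\to K_\psi^h$ be real linear
maps. We write $X_h=X_{Dh}\in M_*$ and $Y_h=X_{D'h}\in N_*$, and extend $X$ and
$Y$ complex linearly to $\mathbb C^d$. Consider the Gaussian shifts
$$
\Ge=(\mathcal R_\varphi,\gamma_{Dh}:h\in\mathbb R^d),\qquad
\Ge'=(\mathcal R_\psi,\gamma_{D'h}:h\in\mathbb R^d).
$$
For $d=1$, the implication (ii) $\Rightarrow$ (iii) below is essentially
Ameur's theorem on Hilbert couples \cite{ameur}.

\begin{theorem}\label{thm:compare}
The following are equivalent.
\begin{enumerate}
\item[(i)] $\delta(\Ge,\Ge')=0$.
\item[(ii)] $g_s^\psi(Y_c)\le g_s^\varphi(X_c)$ for all $c\in\mathbb C^d$ and
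$s\in(0,1)$.
\item[(iii)] There is a linear $*$-preserving map $S:A_\psi\to A_\varphi$ such
that $q_0(Sb)\le q_0(b)$ and $X_c(Sb)=Y_c(b)$ for all $b$ and $c$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) $\Rightarrow$ (ii). Let $\dot\gamma_c$ be the complexified derivative of
$h\mapsto\gamma_{Dh}$ at $0$. For real $h$ it is the normal functional
$x\mapsto\<Dh,x\Omega\>+\<\Omega,xDh\>$. We claim that
\begin{equation}\label{eq:same}
g_s^{\gamma_0}(\dot\gamma_c)=g_s^\varphi(X_c).
\end{equation}

Let $x=\sum_j\lambda_jW(a_j\xi)$ with centered $a_j\in M^h$, and put
$a=i\sum_j\lambda_j\exp(-\varphi(a_j^2)/2)\,a_j$. The one-particle components
of $x\Omega$ and $x^*\Omega$ are $a\xi$ and $a^*\xi$. Hence $q_s(a)\le q_s(x)$,
where the right side refers to $\gamma_0$. Also $\dot\gamma_c(x)=X_c(a)$ by
(\ref{eq:char}). Such $x$ are $*$-strongly dense in $\mathcal R_\varphi$, which
gives $\le$ in (\ref{eq:same}).

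Conversely, let $a=a_1+ia_2$ with centered $a_1,a_2\in M^h$, and put
$$
x_t=\frac1{it}\big(W(ta_1\xi)-1\big)+\frac1t\big(W(ta_2\xi)-1\big).
$$
As $t\to0$, we have $x_t\Omega\to a\xi$, $x_t^*\Omega\to a^*\xi$ and
$\dot\gamma_c(x_t)\to X_c(a)$. This proves (\ref{eq:same}).

By Lemma \ref{lemma:finite}, (i) provides a channel $T$ with
$\gamma_{Dh}\circ T=\gamma_{D'h}$ for all $h$. Differentiating at $0$ and using
(\ref{eq:monotone}) and (\ref{eq:same}), we get (ii).

(ii) $\Rightarrow$ (iii). Regard $X$ and $Y$ as bounded maps
$A_\varphi\to\mathbb C^d$ and $A_\psi\to\mathbb C^d$. For $0<s<1$, the form
$q_s$ gives an equivalent Hilbert norm on each of the two spaces. In these
norms, (ii) says that $YY^*\le XX^*$. So there is a linear map
$S_s:A_\psi\to A_\varphi$ with $XS_s=Y$ and $q_s(S_sb)\le q_s(b)$. We must find
one map that works for all $s$.

Let $F\subset A_\psi$ be a subspace of finite dimension $m$ and let $0<\eps<1$.
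On $L=\{(a,b)\in A_\varphi\oplus F:Xa=Yb\}$ define
$$
Q_s(a,b)=q_s(b)+\eps\|b\|_\psi^2-q_s(a),\qquad0\le s\le1.
$$
For $0<s<1$, this form is positive definite on the graph of $S_s|_F$. Further,
$$
q_0(S_tb)\le\frac{q_t(b)}{1-t}\le q_0(b)+\frac t{1-t}\|b\|_\psi^2,
$$
so $Q_0$ is positive definite on the graph of $S_t|_F$ for small $t$. The case
$s=1$ is symmetric.

By Lemma \ref{lemma:forms}, both $Q_0$ and $Q_1$ are nonnegative on a subspace
of $L$ of dimension $m$. On this subspace
$\|a\|_\varphi^2\le(1+2\eps)\|b\|_\psi^2$, so it is the graph of a linear map
$S_{F,\eps}:F\to A_\varphi$. These maps are uniformly bounded. Let $\hat S$ be
a point-weak cluster point of them as $F$ increases and $\eps\to0$. Then
$X\hat S=Y$, and weak lower semicontinuity gives $q_j(\hat Sb)\le q_j(b)$ for
$j=0,1$.

The involution interchanges $q_0$ and $q_1$, and $X_h,Y_h$ are hermitian for
real $h$. Hence $b\mapsto\hat S(b^*)^*$ has the same properties as $\hat S$.
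The average of the two maps satisfies (iii).

(iii) $\Rightarrow$ (i). The hermitian form $q_0(b)-q_0(Sb)$ is nonnegative.
So it equals $\|Zb\|^2$ for a linear map $Z$ from $A_\psi$ into a Hilbert space
$K$. The formula $b\xi_\psi\mapsto(Sb)\xi_\varphi\oplus Zb$ defines a complex
linear isometry from the closure $K_0$ of $A_\psi\xi_\psi$ into
$K_\varphi\oplus K$.

In the Fock space over any Hilbert space containing $K_0$, the operators $W(v)$
with $v\in K_0$ act only on the tensor factor $\Gamma(K_0)$. Hence there is a
normal unital representation $\pi$ of $\mathcal R_\psi$ on
$\Gamma(K_\varphi)\otimes\Gamma(K)$ with
$$
\pi(W(b\xi_\psi))=W((Sb)\xi_\varphi)\otimes W(Zb),\qquad b\in A_\psi^h.
$$
Applying the vacuum state to the second factor, we obtain a channel
$T:\mathcal R_\psi\to\mathcal R_\varphi$ such that
$$
T(W(b\xi_\psi))=\exp(-\tfrac12\|Zb\|^2)\,W((Sb)\xi_\varphi).
$$
By (\ref{eq:char}), the normal states $\gamma_{Dh}\circ T$ and $\gamma_{D'h}$
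agree on the Weyl operators. They are therefore equal.
\end{proof}

\section{Conversion of models.}\label{sec:global}

Let $U$ be a finite dimensional smooth manifold. Let $\Theta\subset U$ be a
compact set which is the closure of its interior. By a model we mean a family
of normal states $\varphi_\theta$, $\theta\in U$, such that
$\theta\mapsto\xi_\theta=\xi_{\varphi_\theta}$ is of class $C^1$. In other
words, it is a $C^1$ map into the manifold $\mathcal M_0$ of \cite{jencova}.
The model is regular if the states $\varphi_\theta$, $\theta\in\Theta$, are
distinct and the differential $d\varphi_\theta:T_\theta U\to M_*$ is injective
for each $\theta\in\Theta$.

For $r>0$, consider the Gaussian shift
$$
\Ge_\theta(\varphi,r)=
(\mathcal R_{\varphi_\theta},\ \gamma_{\sqrt r\,d\xi_\theta(h)}:\
h\in T_\theta U).
$$
Let $\theta_n\to\theta$ and $m_n/n\to r$, and fix a chart around $\theta$. By
the $C^1$ assumption and Theorem \ref{thm:lan},
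\begin{equation}\label{eq:local}
\big(\varphi_{\theta_n+h/\sqrt n}^{\otimes m_n}\big)_h\ \to\
\Ge_\theta(\varphi,r)\quad\mbox{strongly on every bounded set of }h.
\end{equation}
The same holds if $n$ runs through a subsequence.

\begin{theorem}\label{thm:global}
Let $\varphi_\theta$ be a regular model on $M$ and $\psi_\theta$ any model on
$N$. Let $k_n$ be integers with $k_n/n\to r\in(0,\infty)$, and put
$$
\delta_n=\inf_T\ \sup_{\theta\in\Theta}\
\|\varphi_\theta^{\otimes n}\circ T-\psi_\theta^{\otimes k_n}\|,
$$
where $T$ runs over the channels $N^{\otimes k_n}\to M^{\otimes n}$. Then
\begin{equation}\label{eq:limit}
\lim_n\delta_n=\sup_{\theta\in\Theta}
\delta\big(\Ge_\theta(\varphi,1),\Ge_\theta(\psi,r)\big).
\end{equation}
This limit is zero if and only if
$$
r\,g_s^{\psi_\theta}(d\psi_\theta(c))\le
g_s^{\varphi_\theta}(d\varphi_\theta(c))
$$
for all $\theta\in\Theta$, $s\in(0,1)$ and $c\in T_\theta U\otimes\mathbb C$.
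\end{theorem}

\begin{proof}
The last statement follows from (\ref{eq:limit}) and Theorem \ref{thm:compare}.
Let $\delta_*$ denote the right side of (\ref{eq:limit}).

Let $\theta\in\Theta$ and let $I\subset T_\theta U$ be finite. Choose interior
points $\theta_n$ of $\Theta$ that converge to $\theta$ so slowly that
$\theta_n+I/\sqrt n\subset\Theta$ for large $n$. By (\ref{eq:local}),
$\liminf\delta_n$ is at least the deficiency of the two Gaussian shifts
restricted to $I$. Lemma \ref{lemma:finite} now gives
$\liminf\delta_n\ge\delta_*$.

For the upper bound, we spend a small part of the sample on locating $\theta$.
Fix a Riemannian metric on $U$, and let $\dist$ be its distance truncated at
$1$. The letter $C$ will denote constants that depend only on the models, on
$\Theta$ and on this metric.

There are $a_1,\dots,a_l\in M^h$ such that the map
$F(\theta)=(\varphi_\theta(a_j))_j$ satisfies
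$$
\dist(\theta,\theta')\le C|F(\theta)-F(\theta')|,\qquad
\theta,\theta'\in\Theta.
$$
Indeed, by injectivity of $d\varphi_\theta$ and compactness, finitely many
observables give this inequality near the diagonal of $\Theta\times\Theta$.
Finitely many more separate the remaining compact set of pairs.

Fix $0<\eps<1$ and $L>0$, and let $m=\lceil\eps n\rceil$ with $n$ large.
Measure each $a_j$ on its own group of $\lfloor m/l\rfloor$ among the first $m$
copies, and let $\hat F$ be the vector of empirical means. Let $\hat\theta$
minimize $|F(\cdot)-\hat F|$ over a fixed finite $m^{-1/2}$-net in $\Theta$,
with ties broken by a fixed order. Then
$|F(\hat\theta)-F(\theta)|\le2|\hat F-F(\theta)|+Cm^{-1/2}$. The mean square of
$|\hat F-F(\theta)|$ is at most $C/m$, so Chebyshev's inequality gives
\begin{equation}\label{eq:estimate}
\mathrm{Prob}_\theta\big\{\dist(\hat\theta,\theta)>L/\sqrt n\big\}
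\le\frac C{\eps L^2},\qquad\theta\in\Theta.
\end{equation}

For $\theta'\in\Theta$, let $\delta_n(\theta')$ be the deficiency of
$(\varphi_\theta^{\otimes(n-m)})$ with respect to
$(\psi_\theta^{\otimes k_n})$, where $\theta$ runs over the points of $\Theta$
within distance $L/\sqrt n$ of $\theta'$. We claim that
\begin{equation}\label{eq:uniform}
\limsup_n\ \sup_{\theta'\in\Theta}\delta_n(\theta')\le\delta_*+C\eps L.
\end{equation}
By compactness, it is enough to consider a subsequence of $n$ and points
$\theta'_n\to\theta_0$. Take a chart that is orthonormal at $\theta_0$. For
large $n$, the relevant parameters have the form $\theta_n'+h/\sqrt n$ with
$|h|\le2L$. By (\ref{eq:local}), the two experiments converge on this ball to
$\Ge_{\theta_0}(\varphi,1-\eps)$ and $\Ge_{\theta_0}(\psi,r)$. By
(\ref{eq:lip}), the states of the first shift differ on this ball from those of
$\Ge_{\theta_0}(\varphi,1)$ by at most $C\eps L$. This proves
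(\ref{eq:uniform}).

Let $T_{\theta'}$ be a channel attaining $\delta_n(\theta')$, and let
$P_{\theta'}\in M^{\otimes m}$ be the projection of the event
$\hat\theta=\theta'$. Then
$$
T(y)=\sum_{\theta'}P_{\theta'}\otimes T_{\theta'}(y)
$$
is a channel $N^{\otimes k_n}\to M^{\otimes n}$. By (\ref{eq:estimate}) and
(\ref{eq:uniform}),
$$
\limsup_n\delta_n\le\delta_*+C\eps L+\frac C{\eps L^2}.
$$
It remains to take $L=\eps^{-2/3}$ and let $\eps\to0$.
\end{proof}

\begin{coro}\label{coro:rate}
The optimal rate of conversion of a regular model $\varphi_\theta$ into a model
$\psi_\theta$, with error tending to zero uniformly on $\Theta$, is
$$
\inf_{\theta\in\Theta}\ \inf_{0<s<1}\ \inf_{c\ne0}\
\frac{g_s^{\varphi_\theta}(d\varphi_\theta(c))}
{g_s^{\psi_\theta}(d\psi_\theta(c))}.
$$
For two regular models, the Le Cam distance between
$(\varphi_\theta^{\otimes n}:\theta\in\Theta)$ and
$(\psi_\theta^{\otimes n}:\theta\in\Theta)$ tends to zero if and only if they
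induce the same forms $g_s$, $0<s<1$, on $T_\theta U\otimes\mathbb C$ for all
$\theta\in\Theta$.
\end{coro}

\begin{example}
Let a compact Lie group $G$ act continuously on $M$ and on $N$. Let $\varphi$
and $\psi$ be normal states whose stabilizers satisfy
$G_\varphi\subset G_\psi$. Suppose that $\xi_\varphi$ and $\xi_\psi$ lie in the
domains of the generators of the induced unitary representations on $L_2(M)$
and $L_2(N)$. For density operators, this means that the Wigner--Yanase skew
informations of the generators are finite. The two orbits are then models on
$\Theta=U=G/G_\varphi$, and the first is regular. Averaging a channel over $G$
makes it covariant and does not increase its maximal error. So Corollary
\ref{coro:rate} gives the rate at which covariant channels convert $\varphi$
into $\psi$, in any dimension.
\end{example}

\section{The matrix case.}

Let $U$ be the manifold of invertible $k\times k$ density matrices, and let
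$\Theta\subset U$ be as in the previous section. The square root is smooth on
$U$, so the family of all $\rho\in U$ is a regular model. Its complexified
tangent space consists of all matrices of trace zero.

Let $f$ be any $C^1$ map from $U$ to the invertible density matrices of some
fixed size. It need not be affine. By Theorem \ref{thm:global}, $n$ copies of
an unknown state $\rho\in\Theta$ can be turned into $\lfloor rn\rfloor$ copies
of $f(\rho)$ with vanishing error if and only if
\begin{equation}\label{eq:contract}
r\,g^{f(\rho)}(df_\rho(X))\le g^\rho(X)
\end{equation}
for all $\rho\in\Theta$, all complex matrices $X$ of trace zero and all
mixtures $g$ of the forms (\ref{eq:petz}). The values $s=0,1$ are included by
continuity. For $r=1$, the maps that contract every monotone metric are thus
exactly those that can be carried out asymptotically without loss of copies.

The complex tangent vectors cannot be omitted, as the last example shows.

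\begin{example}
Let $f$ be the transposition. It preserves every $\alpha$-divergence, and it
preserves the values of the forms (\ref{eq:petz}) on self-adjoint matrices. Let
$p_i$ be the eigenvalues of $\rho$, and let $X_{ij}$ be the entries of $X$ in
an eigenbasis. Then
$$
g_s^\rho(X)=\sum_{i,j}\frac{|X_{ij}|^2}{(1-s)p_i+sp_j},\qquad
g_s^{f(\rho)}(df_\rho(X))=g_{1-s}^\rho(X).
$$
Hence (\ref{eq:contract}) holds at $\rho$ if and only if $r\le p_i/p_j$ for all
$i,j$. The optimal rate of transposition on $\Theta$ is therefore
$$
\min_{\rho\in\Theta}\ \frac{\lambda_{\min}(\rho)}{\lambda_{\max}(\rho)},
$$
where $\lambda_{\min}$ and $\lambda_{\max}$ are the least and the greatest
eigenvalue.
\end{example}

\end{document}
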